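\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Universal rate and profile of chemotactic collapse]{Universal rate and profile of chemotactic collapse for indirect signal production in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

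\begin{abstract}
We classify the finite-time singularities of radially symmetric solutions to the chemotaxis system with indirect signal production in the unit ball of $\R^4$. Both the parabolic-elliptic-parabolic model of Tao and Winkler ($\tau=0$) and the fully parabolic model of Fujie and Senba ($\tau=1$) are covered, with no restriction on the size or shape of the data. For every solution that blows up at a finite time $T$, we prove that
\begin{itemize}
\item a single steady state concentrates at an explicit scale, and
\[
\|u(\cdot,t)\|_{L^\infty}\sim\frac{1944}{(5+2\tau)^2}\cdot\frac{\ln^2(T-t)}{(T-t)^2};
\]
\item the density left around the Dirac mass at time $T$ is asymptotic to $\frac{16}{27}(5+2\tau)^2|x|^{-4}\ln^{-2}|x|$.
\end{itemize}
This behavior is stable under radial perturbations. Unless the total mass equals $64\pi^2$, it is the only way in which a radial solution can be unbounded.
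\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the way in which radially symmetric solutions of the chemotaxis system with indirect signal production
\begin{equation}\label{sys}
\begin{cases}
u_t=\Delta u-\nabla\cdot(u\nabla v), & x\in\Omega,\ t>0,\\
\tau v_t=\Delta v-\tau v-(1-\tau)\mu(t)+w, & x\in\Omega,\ t>0,\\
w_t=\Delta w-\delta w+u, & x\in\Omega,\ t>0,\\
\partial_\nu u=\partial_\nu v=\partial_\nu w=0, & x\in\partial\Omega,\ t>0,\\
(u,\tau v,w)(\cdot,0)=(u_0,\tau v_0,w_0), & x\in\Omega,
\end{cases}
\end{equation}
become singular. Here $\Omega=B_1\subset\R^4$, $\tau\in\{0,1\}$, $\delta>0$, and $\mu(t)$ is the mean value of $w(\cdot,t)$. We always assume that
\begin{equation}\label{data}
\begin{gathered}
u_0\not\equiv0,\ \tau v_0 \text{ and } w_0 \text{ are nonnegative radial functions in } W^{1,\infty}(\Omega),\\
\text{and, if }\tau=1,\text{ that } v_0,w_0\in C^2(\overline\Omega)\text{ with }\partial_\nu v_0=\partial_\nu w_0=0 .
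\end{gathered}
\end{equation}
For $\tau=0$ we normalize $\int_\Omega v=0$. In this model the cells $u$ follow a signal $v$ which is secreted by a second, non-chemotactic population $w$.

Dimension four plays the same role for \eqref{sys} as dimension two does for the system
\begin{equation}\label{JL}
u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad 0=\Delta v-\tilde\mu+u
\end{equation}
of J\"ager and Luckhaus \cite{JL}. The theory of \eqref{JL} developed in two stages. First, Nagai \cite{Nagai} identified the critical mass $8\pi$, and Senba and Suzuki \cite{SS} showed that blowup produces a Dirac mass. The second stage concerns the mechanism of the collapse. Herrero and Vel\'azquez \cite{HV96} constructed a solution that concentrates a steady state. In the whole plane, Rapha\"el and Schweyer \cite{RS} and Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN} proved that this behavior is stable and determined its scale,
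\begin{equation}\label{planar}
\lambda(t)\sim\mathrm{const}\cdot\sqrt{T-t}\;\e^{-\sqrt{|\ln(T-t)|/2}} .
\end{equation}
Mizoguchi \cite{Miz} then showed that all radial blowup solutions obey \eqref{planar}; see also Buseghin and Collot \cite{BC}. That proof reduces the system to one scalar equation and compares a given solution with the known examples. For the fully parabolic planar system, a particular collapsing solution was constructed in \cite{HV97}.

For \eqref{sys} with $\tau=\delta=1$, Fujie and Senba \cite{FS17} found a Lyapunov functional and proved that radial solutions of mass below $64\pi^2$ are bounded. They obtained unbounded solutions of larger mass under mixed boundary conditions \cite{FS19}. See \cite{HL} for the Cauchy problem. The model with $\tau=0$ is due to Tao and Winkler \cite{TW}. The first stage of the radial theory was completed by Mao, Liu and Li:
\begin{itemize}
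\item For $\tau=0$, finite-time blowup occurs at every mass above $64\pi^2$ and at no mass below it. Each such solution satisfies $u(\cdot,t)\rightharpoonup m_\star\delta_0+f$ with some $m_\star\geq64\pi^2$ and $f\in L^1(\Omega)$ \cite{MLL25}.
\item For $\tau=\delta=1$, finite-time blowup occurs at every mass above $64\pi^2$ as well \cite{MLL26}.
\end{itemize}
These results support the expectation, discussed in \cite{MLL25}, that the singularities of \eqref{sys} resemble those of \eqref{JL}. However, the proofs of blowup are by contradiction. As far as we know, neither a rate nor a profile has been determined for any blowup solution of \eqref{sys} in dimension four.

\subsection*{Main results}

We carry out the second stage for both models. Recall from \cite{FS17} the steady state
\[
X_0(x):=\frac{384}{(1+|x|^2)^4},\qquad Y_0(x):=\frac{16(2+|x|^2)}{(1+|x|^2)^2},\qquad x\in\R^4,
\]
and put
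\begin{equation}\label{kappa}
\kappa:=\frac{4(5+2\tau)}{9}.
\end{equation}

\begin{theorem}\label{thm}
Let $\tau\in\{0,1\}$ and $\delta>0$, and assume \eqref{data}. Suppose that the classical solution of \eqref{sys} has a finite maximal existence time $T$. Then there is a positive function $\lambda$ with the following properties as $t\uparrow T$.
\begin{enumerate}
\item[(i)] \emph{Rate.}
\[
\lambda^2(t)=\kappa\,\frac{T-t}{|\ln(T-t)|}\Big(1+O\big(|\ln(T-t)|^{-1/10}\big)\Big).
\]
\item[(ii)] \emph{Profile.} Uniformly in $x\in\overline\Omega$,
\[
\lambda^4(t)u(x,t)-X_0\Big(\frac{x}{\lambda(t)}\Big)\to0
\quad\text{and}\quad
\lambda^2(t)w(x,t)-Y_0\Big(\frac{x}{\lambda(t)}\Big)\to0 .
\]
In particular,
\[
\lim_{t\uparrow T}\frac{(T-t)^2}{\ln^2(T-t)}\|u(\cdot,t)\|_{L^\infty(\Omega)}=\frac{1944}{(5+2\tau)^2}.
\]
\item[(iii)] \emph{Final state.} $u(\cdot,t)\rightharpoonup64\pi^2\delta_0+f$ as measures on $\overline\Omega$, where $f\in L^1(\Omega)\cap C^\infty(\overline\Omega\setminus\{0\})$ and
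\[
\lim_{x\to0}|x|^4\ln^2|x|\;f(x)=3\kappa^2 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The analogy with \eqref{JL} thus holds for the profile, but not for the rate. The ratio $\lambda^2/(T-t)$ decays much more slowly than in \eqref{planar}. Its leading coefficient does not depend on the data or on $\delta$, but it distinguishes the two models: $\kappa=20/9$ for $\tau=0$ and $\kappa=28/9$ for $\tau=1$.
\end{remark}

\begin{remark}
The system \eqref{sys} does not reduce to a scalar equation, and no example is available for comparison. We use instead a rigidity identity, \eqref{Q} below, through which the energy dissipation controls the distance to the steady states pointwise.

Several ingredients are borrowed. Cumulated densities come from \cite{JL,TW}, and our energy is a localized and augmented form of that in \cite{FS17}. Bounding the energy by its dissipation to get a superlinear differential inequality is an idea of Winkler \cite{Win}, used in critical dimensions in \cite{MW,MLL26}. Rescaling the collapse at the parabolic scale follows Suzuki \cite{Suz}, and the division into a core and a linear outer region follows \cite{HV96}. The alternative between a neutral mode and decaying modes is familiar from semilinear heat equations \cite{FK}. The majorant \eqref{envelope} imitates the frequency envelopes of \cite{Tao}. The identities of Lemma~\ref{le:identities} are in the spirit of Pohozaev, Bogomolny and Obata.
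\end{remark}

Two complements follow from the same estimates. The first excludes other kinds of unbounded behavior.

\begin{proposition}\label{prop:global}
Assume \eqref{data} and $\int_\Omega u_0\neq64\pi^2$. If the solution of \eqref{sys} is global, then $u$ is bounded in $\Omega\times(0,\infty)$.
\end{proposition}

At mass exactly $64\pi^2$, solutions are global by Theorem~\ref{thm}(iii); we do not decide whether they are bounded. The second complement says that the collapse is stable.

\begin{proposition}\label{prop:stable}
Within the class \eqref{data}, with the norms indicated there, the data leading to finite-time blowup form an open set. The blowup time is continuous on this set.
\end{proposition}

Section~\ref{sec:formal} reformulates the problem and explains where the rate comes from. Section~\ref{sec:energy} contains estimates valid for all radial solutions. Section~\ref{sec:collapse} describes the collapse in terms of a still unknown scale. Theorem~\ref{thm} is proved in Section~\ref{sec:rate}, and the two propositions in Section~\ref{sec:complements}.

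\section{Reformulation and a formal derivation of the rate}\label{sec:formal}

In this section we collect the algebraic identities behind the proof and outline their use.

\subsection{Cumulated densities}

By the standard local theory (see \cite[Section~2]{TW} and \cite[Section~4]{FS17}), \eqref{sys} has a unique classical solution on a maximal interval $[0,T)$. It is radial and smooth in $\overline\Omega\times(0,T)$, with $u>0$, $w\geq0$ and $\tau v\geq0$ there. It depends continuously on the data on compact subintervals of $[0,T)$. If $T<\infty$, then $u$ is unbounded. The mass of $u$ is conserved, and $\int_\Omega v$, $\mu$ and all derivatives of $\mu$ are bounded.

Write $r=|x|$ and $\xi=\ln r$. \emph{Throughout the paper, a prime denotes $r\partial_r=\partial_\xi$.} Put
\[
m:=\int_0^ru\rho^3\dd\rho,\qquad p:=-rv_r,\qquad q:=\frac1{r^2}\int_0^rw\rho^3\dd\rho,\qquad z:=q-p .
\]
Then $r^4u=m'$ and $r^2w=q'+2q$, and the critical mass corresponds to $m=32$. Integrating the first and third equations of \eqref{sys} over $B_r$ gives
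\begin{align}
r^2m_t&=m''+(p-4)m',\label{eq:m}\\
r^2q_t&=q''-4q+m-\delta r^2q.\label{eq:q}
\end{align}
The second equation reads $\tau(v_t+v)+(1-\tau)\mu=r^{-2}(z'+2z)$. Differentiating it, we find
\begin{equation}\label{eq:zell}
z''-4z=-\tau r^2(p_t+p),
\end{equation}
and hence
\begin{equation}\label{eq:R}
\cR:=p''-4p+m=r^2(q_t+\tau p_t+\delta q+\tau p).
\end{equation}
We also note that
\begin{equation}\label{eq:z}
z=\tfrac14\mu r^2\quad\text{if }\tau=0,\qquad
r^2z_t=z''-4z+r^2(q_t+p)\quad\text{if }\tau=1 .
\end{equation}
Locally uniformly in $t\in(0,T)$, we have $m=O(r^4)$ and $p,q=O(r^2)$ as $r\to0$, and likewise for their derivatives in $\xi$ and $t$. For this reason no boundary terms at $r=0$ will appear.

\subsection{Stationary solutions}

The steady state $(X_0,Y_0)$ at scale $\lambda>0$ corresponds to
\[
p_\lambda=q_\lambda=\frac{8r^2}{\lambda^2+r^2},\qquad
m_\lambda=\frac{32r^4(3\lambda^2+r^2)}{(\lambda^2+r^2)^3},\qquad
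m_\lambda'=\frac{384\lambda^4r^4}{(\lambda^2+r^2)^4}.
\]
We also set $(m_\infty,p_\infty):=(0,0)$ and $(m_0,p_0):=(32,8)$. With $r^2/(\lambda^2+r^2)$ as variable of integration, one computes for $0<\lambda<\infty$ that
\begin{equation}\label{integrals}
\int_0^\infty(32-m_\lambda)\,r\dd r=32\lambda^2,\qquad
\int_0^\infty(p_\lambda-8)m_\lambda'\,r^3\dd r=-384\lambda^4 .
\end{equation}
Consider the polynomials
\[
g=g(p):=2p-\tfrac14p^2,\qquad a=a(p):=2-\tfrac12p,\qquad M=M(p):=\tfrac32p^2-\tfrac18p^3 .
\]
They satisfy
\begin{equation}\label{poly}
\frac{\mathrm dg}{\mathrm dp}=a,\quad \frac{\mathrm dM}{\mathrm dp}=\frac32g,\quad a^2=4-g,\quad M=4p-ag,\quad aM=g^2-p^2 ,
\end{equation}
and we have $p_\lambda'=g(p_\lambda)$ and $m_\lambda=M(p_\lambda)$. The defects
\[
y:=p'-g(p),\qquad k:=M(p)-m,\qquad H:=m'+(p-4)m+\tfrac12p'^2-2p^2
\]
all vanish on the steady states. We write
\[
\Gamma:=|y|+|k|+|H|+|z|+|z'| .
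\]

\begin{lemma}\label{le:identities}
We have
\begin{gather}
H'=r^2m_t+p'\cR,\label{H}\\
m'=\tfrac32g^2+H-2ak-gy-\tfrac12y^2,\label{mprime}\\
y'=-ay+k+\cR,\qquad k'=2ak+\big(2g+\tfrac12p'\big)y-H.\label{yk}
\end{gather}
Moreover, $Q:=yk-\frac12ay^2$ and $\beta:=3+a+g+\frac34p'$ satisfy
\begin{equation}\label{Q}
r^2(r^{-2}Q)'=(k-y)^2+\beta y^2+(k-ay)\cR-yH .
\end{equation}
\end{lemma}

\begin{proof}
\eqref{H} follows from \eqref{eq:m} and the definition of $\cR$. For \eqref{mprime}, insert $m=M-k$ and $p'=g+y$ into $H$, and use $4-p=2a$ and $aM=g^2-p^2$. Next,
\[
y'=\cR+4p-m-a(g+y)\quad\text{and}\quad k'=\tfrac32g(g+y)-m',
\]
which give \eqref{yk} by \eqref{poly} and \eqref{mprime}. Since $a'=-p'/2$, we obtain from \eqref{yk} that
\[
Q'=k^2+\big(a^2+2g+\tfrac34p'\big)y^2+(k-ay)\cR-yH .
\]
Subtracting $2Q$ and using $a^2=4-g$ yields \eqref{Q}.
\end{proof}

The point of \eqref{Q} is that $\beta\geq1$ whenever $0\leq p\leq8$ and $p'\geq0$.

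\subsection{A formal derivation}

This subsection is heuristic and is not used in the proofs. Suppose that the solution is close to the steady state of scale $\lambda(t)$, with $b:=\lambda^2/(T-t)\ll1$. Let $\alpha$ be the excess $m-32$ at distances $\lambda\ll r\lesssim\sqrt{T-t}$. There $H\approx4\alpha$, so integrating \eqref{H} and using \eqref{integrals} gives
\[
6\kappa(\lambda^2)_t\approx-\alpha .
\]
Outside the core $p\approx8$, and \eqref{eq:m} becomes the radial heat equation in $\R^6$. The tail $m_\lambda-32\approx-96\lambda^4r^{-4}$ is a multiple of the fundamental solution of the Laplacian in $\R^6$, and so it acts as a point sink. This leads to
\[
\alpha_s\approx-6b^2,\qquad s:=-\ln(T-t).
\]
If $b$ varies slowly, then $\alpha\approx6\kappa b$, and therefore $b\approx\kappa/s$. We shall establish both laws for arbitrary solutions, with errors smaller by a fixed power, and then show that $b$ must vary slowly.

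\section{Local energy estimates}\label{sec:energy}

Here we show that every radial solution is almost stationary on small scales at most times. We allow $T\leq\infty$, fix $t_0\in(0,T)$, and consider times $t\geq t_0$.

In this section, the constants $c,C>0$ depend on the solution only through $\delta$, $t_0$ and an upper bound for $\|u_0\|_{L^1}+\|\tau v_0\|_{L^1}+\|w_0\|_{L^\infty}$. In arguments by compactness, the solution may vary subject to this bound.

\subsection{Preliminaries}

We start with bounds that are invariant under scaling.

\begin{lemma}\label{le:bounds}
For all integers $i,j\geq0$,
\[
r^{2j}\big|\partial_\xi^i\partial_t^j(m,p,q)\big|\leq C_{ij}\quad\text{in }(0,1]\times[t_0,T).
\]
In particular, if $T<\infty$, then $m,p,q$ extend smoothly to $(0,1]\times[t_0,T]$.
\end{lemma}

\begin{proof}
Mass conservation bounds $m$, and the maximum principle for \eqref{eq:q} then bounds $q$. Near a point $(r_1,t_1)$, use the variables $\xi$ and $(t-t_1)/r_1^2$. In these, \eqref{eq:m}, \eqref{eq:q} and the second equation in \eqref{eq:z} are uniformly parabolic on backward cylinders of fixed size. At $r=1$ they carry the Dirichlet data $m=\mathrm{const}$ and $q=z=\mu/4$. Local $L^p$ estimates \cite{LSU} bound $q'$, so that $w\leq Cr^{-2}$ for $t\geq t_0/4$.

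If $\tau=0$, then $p$ is bounded by \eqref{eq:z}. If $\tau=1$, recall that the gradient of the Neumann heat kernel of $\Omega$ is at most $Ct^{-5/2}\e^{-|x-\tilde x|^2/(Ct)}$. Duhamel's formula, started at $t_0/4$, gives
\[
|\nabla v(x,t)|\leq C+C\int_{\R^4}|x-\tilde x|^{-3}|\tilde x|^{-2}\dd\tilde x\leq\frac C{|x|}\quad\text{for }t\geq t_0/2 .
\]
So $p$ is bounded in this case too. Local $L^p$ estimates, applied to $m$ and $q$ and then to $z$, make all three functions and their $\xi$-derivatives uniformly H\"older continuous. Repeated use of the Schauder estimates in the same order completes the proof.
\end{proof}

Arbitrarily small losses in exponents will be harmless, so we write
\[
F\preceq G\quad\text{if for every }\eta\in(0,1)\text{ there is }C_\eta\text{ such that }|F|\leq C_\eta G^{1-\eta}.
\]
Suppose that a function of one variable obeys fixed bounds for its derivatives of every order on an interval of fixed length, and that its $L^2$ or $L^\infty$ norm is at most $G$. By the Gagliardo--Nirenberg inequality, the function and each of its derivatives are then $\preceq G$ on that interval. We refer to this fact, combined with Lemma~\ref{le:bounds}, as \emph{interpolation}.

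\begin{lemma}\label{le:liouville}
Let $r_j\to0$ and $t_j\in[t_0,T]$, $t_j<\infty$. A subsequence of $(m,p,q)(r_jr,t_j+r_j^2t)$ converges in $C^\infty_{\mathrm{loc}}((0,\infty)\times(-\infty,0])$ to some $(\bar m,\bar p,\bar q)$. If $\bar m$ is constant, then $\bar p=\bar q=\bar m/4$.
\end{lemma}

\begin{proof}
Compactness follows from Lemma~\ref{le:bounds}. Every bounded solution of $r^2F_t=F''-4F$ in $(0,\infty)\times(-\infty,0]$ vanishes. Indeed, after rescaling around a maximizing sequence and passing to the limit, we may assume that $\sup|F|$ is attained, and the equation excludes a positive maximum or a negative minimum. We apply this first to $\bar q-\bar m/4$, using \eqref{eq:q}, and then to $\bar q-\bar p$, using \eqref{eq:z}.
\end{proof}

We also need a scale-invariant $\eps$-regularity statement.

\begin{lemma}\label{le:epsreg}
There are $c_*,\gamma\in(0,1/2)$ with the following property. If $\ell\leq1$ and $m(\ell,\cdot)\leq c_*$ on $[t_1-\ell^2,t_1]\subset[t_0,T)$, then $\ell^4u(\ell\,\cdot,t_1)$ and $\ell^2w(\ell\,\cdot,t_1)$ are bounded by $C$ in $C^\gamma(B_{c_*/2})$.
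\end{lemma}

\begin{proof}
Put $\rho=c_*\ell$ and $t_2=t_1-\rho^2$. If $c_*$ is small, then $p\leq1/2$ in $(0,\rho]\times[t_2,t_1]$. Otherwise we let $c_*\to0$ and rescale around points where this fails. Since $m$ increases in $r$, the limit has $\bar m=0$ and $\bar p(1,0)\geq1/2$, contrary to Lemma~\ref{le:liouville}.

In the region $r^2<t-t_2\leq\rho^2$, the function $B=\|m\|_{L^\infty}r^3(t-t_2)^{-3/2}$ satisfies
\[
r^2B_t-B''-(p-4)B'=\Big(3-3p-\frac{3r^2}{2(t-t_2)}\Big)B\geq0 .
\]
Hence $m\leq B$ there. Rescale parabolically so that $\rho=1$. Then $m\leq Cr^3$ for $r\leq1$ on the last half of the time interval, and $m'\leq Cr^{5/2}$ by interpolation. Thus $u\leq C|x|^{-3/2}$ is bounded in $L^\infty_tL^{5/2}_x$, while $w\leq C|x|^{-2}$ and $|\nabla v|\leq C|x|^{-1}$. As $5/2>2$, interior estimates for the heat equation bound $w$ in a H\"older norm. The differentiated equation for $v$ then bounds $\nabla v$. Finally, $u$ solves an equation in divergence form with bounded drift, and so it is bounded in a H\"older norm as well \cite{LSU}.
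\end{proof}

\subsection{Distance to the stationary solutions}

For $R\leq1/2$ define the local dissipation
\[
D_R(t):=\int_0^R\Big(\frac{m_t^2}{m'}+p_t^2+q_t^2\Big)r\dd r .
\]
For a smooth function $F=O(r^2)$, the Cauchy--Schwarz and Hardy inequalities give
\begin{equation}\label{hardy}
\sup_{r\leq R}\frac{F^2}{r^2}+\int_0^RF^2\frac{\dd r}{r^3}\leq C\int_0^RF'^2\frac{\dd r}{r^3}.
\end{equation}
Since $m'$ and $p'$ are bounded, \eqref{eq:zell}, \eqref{eq:R} and \eqref{H} therefore imply
\begin{equation}\label{residual}
\sup_{r\leq R}\frac{H^2}{r^2}+\int_0^R\big(\cR^2+H^2+(z''-4z)^2\big)\frac{\dd r}{r^3}\leq C(D_R+1).
\end{equation}

We first check that \eqref{Q} is coercive on small scales.

\begin{lemma}\label{le:beta}
There is $c_0\in(0,1/2)$ such that $\beta(r,t)\geq1/2$ whenever $r\leq c_0R$ and $r^2(D_R(t)+1)\leq c_0^2$.
\end{lemma}

\begin{proof}
Otherwise there are $r_j,t_j,R_j$ with $\beta(r_j,t_j)<1/2$, $r_j/R_j\to0$ and $r_j^2(D_{R_j}(t_j)+1)\to0$. Along a subsequence, the functions $\xi\mapsto(m,p)(r_j\e^\xi,t_j)$ converge in $C^\infty_{\mathrm{loc}}(\R)$. The limit $(\bar m,\bar p)$ is bounded with bounded derivatives, and $\bar m$ is nondecreasing. By \eqref{residual}, it satisfies $\cR=H=0$.

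From $\cR=0$ we get $\bar p=\frac14\e^{-2|\cdot|}*\bar m$, so $\bar p$ is nondecreasing. As $\xi\to\pm\infty$, the quantities $\bar m'$, $\bar p'$ and $\bar m-4\bar p$ tend to zero. Then $H=0$ gives $\bar p(\bar p-8)\to0$. Hence $0\leq\bar p\leq8$, and $\beta\geq1$ for the limit, a contradiction.
\end{proof}

With this $c_0$, define
\[
A_R(t):=R^2+\sup_{c_0R\leq r\leq R}\big(|m-32|+|p-8|+|q-8|\big),\qquad
N_R(t):=\Big(D_R+\frac{A_R}{R^2}\Big)^{1/2}.
\]
Note that $A_R\leq C$ and $N_R^2\geq D_R+1$.

\begin{lemma}\label{le:defect}
For all $t\in[t_0,T)$ and $0<r\leq R\leq1/2$, we have $\Gamma(r,t)\leq CN_R(t)\,r$.
\end{lemma}

\begin{proof}
Write $N=N_R(t)$ and $R_1=\min\{R,c/N\}$ with a small $c\leq c_0$. As $\Gamma$ is bounded, it suffices to consider $r\leq R_1$. Interpolation gives
\[
\Gamma+|\beta-1|\leq CA_R^{1/2}\leq CNR\quad\text{on }[c_0R,R].
\]
If $R_1\geq c_0R$, then $NR\leq c/c_0$. Together with Lemma~\ref{le:beta}, this shows that $\beta\geq1/2$ on all of $(0,R_1]$ when $c$ is small. Moreover, $\Gamma(R_1)\leq CNR_1$ for either value of $R_1$.

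We integrate \eqref{Q} and the identity
\[
r^2(r^{-2}zz')'=(z'-z)^2+3z^2+z(z''-4z)
\]
over $(0,R_1)$ against $r^{-3}\dd r$. The boundary terms are at most $CN^2$. By \eqref{residual} and Young's inequality,
\[
\int_0^{R_1}\big(y^2+k^2+z^2+z'^2\big)\frac{\dd r}{r^3}\leq CN^2 .
\]
By \eqref{yk} and \eqref{residual}, the same bound holds for $y'$, $k'$ and $z''$. Now apply \eqref{hardy}.
\end{proof}

Small defects force the solution to be near a steady state. We measure the distance by
\[
\Xi_\lambda:=|m-m_\lambda|+|m'-m_\lambda'|+|p-p_\lambda|+|p'-p_\lambda'|+|z|+|z'| .
\]

\begin{lemma}\label{le:close}
Let $t\in[t_0,T)$ and $R\leq1/2$.
\begin{enumerate}
\item[(a)] There is $\lambda\in(0,\infty]$ such that $\Xi_\lambda\leq CN_R\,r$ on $(0,R]$.
\item[(b)] If $\Gamma\leq d\leq1/2$ on $(0,R]$ and $p(R)>4$, then the equation $p=4$ has exactly one root $\lambda$ in $(0,R]$. Moreover, $p'(\lambda)\geq1$, and $\Xi_\lambda\leq Cd$ on $(0,R]$.
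\end{enumerate}
\end{lemma}

\begin{proof}
In case (b) let $R_1=R$. In case (a) let $R_1=\min\{R,c/N_R\}$ with $c$ small; again only $r\leq R_1$ matters. In both cases $|y|\leq1/2$ on $(0,R_1]$. Hence $p'=g+y\geq1$ wherever $1\leq p\leq7$, and $p$ crosses each of these levels at most once.

If $p(R_1)\geq4$, let $\lambda=r_*$ be the root of $p=4$. Otherwise let $\lambda=\infty$ and $r_*=R_1$. The latter can only happen in case (a) with $R_1=c/N_R$, because $R_1=R$ implies $A_R\leq c^2$. The difference $h=p-p_\lambda$ solves
\[
h'=Vh+y,\qquad V:=\tfrac14(8-p-p_\lambda).
\]
The coefficient $V$ is bounded. It satisfies $V\geq3/2$ for $r\leq\e^{-3}r_*$, and $V\leq-1/2$ for $2r_*\leq r\leq R_1$. Also $h(r_*)=0$ if $\lambda<\infty$, and $|h(r_*)|\leq C\leq CN_Rr_*$ if $\lambda=\infty$.

Variation of constants, from $r_*$ in both directions, now gives $|h|\leq CN_Rr$ in case (a) and $|h|\leq Cd$ in case (b). Finally, $\Xi_\lambda\leq C(|h|+\Gamma)$ by \eqref{mprime} and the definitions of $y$ and $k$.
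\end{proof}

\subsection{A localized Lyapunov functional}

Put
\begin{equation}\label{L}
\begin{split}
L&:=m'\ln m'+(4-p)m+\tfrac12p'^2+2p^2\\
&\phantom{:}=m'\ln m'-(p-4)(m-32)+\tfrac12p'^2+2(p-8)^2 .
\end{split}
\end{equation}
Fix $c_1>0$ with $c_1m'\leq1$, and define
\[
\cE:=L+\frac\tau2(z'^2+4z^2)+\frac{c_1}2(r^2q_t)^2,\qquad E_R(t):=\int_0^R\cE\,\frac{\dd r}r .
\]
The last term of $\cE$ is added so that the dissipation also controls $q_t$. On a steady state $H=0$, and $L$ becomes $L_\lambda=m_\lambda'\ln m_\lambda'+m_\lambda'+p_\lambda'^2$. The integral $E_*:=\int_0^\infty L_\lambda\,r^{-1}\dd r$ converges absolutely and does not depend on $\lambda\in(0,\infty)$.

\begin{lemma}\label{le:energy}
For $t\in[t_0,T)$ and $0<\rho\leq R\leq1/2$,
\begin{gather}
R^2\Big(\frac{\mathrm d}{\mathrm dt}E_R+cD_R\Big)_+\preceq A_R,\label{dE}\\
E_\rho-E_*\preceq N_R\,\rho+|m(\rho,t)-32|.\label{Ebound}
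\end{gather}
The estimate \eqref{Ebound} remains true if $\cE$ is replaced by $L$ in the definition of $E_\rho$.
\end{lemma}

\begin{proof}
From \eqref{eq:m}, \eqref{eq:zell} and the time derivative of \eqref{eq:q}, respectively, we obtain
\begin{align*}
L_t&=\big(m_t(1+\ln m')+p'p_t\big)'-r^2\frac{m_t^2}{m'}-p_t\cR,\\
\tfrac\tau2(z'^2+4z^2)_t&=\tau(z'z_t)'+\tau r^2z_t(p_t+p),\\
\tfrac12\big((r^2q_t)^2\big)_t&=\big(r^2q_t(q_t'-q_t)\big)'-r^2\big(q_t'^2+2q_t^2-q_tm_t\big)-\delta r^4q_t^2 .
\end{align*}
Here $p_t\cR=r^2p_t\big((1+\tau)p_t+z_t+\delta q+\tau p\big)$. The terms $r^2p_tz_t$ cancel if $\tau=1$, and $z_t$ is bounded if $\tau=0$. Hence
\[
\cE_t\leq\Phi'-r^2\Big(\frac{3m_t^2}{4m'}+p_t^2+c_1q_t^2\Big)+Cr^2\big(|p_t|+|q_t|\big),
\]
where $\Phi=m_t(1+\ln m')+p'p_t+\tau z'z_t+c_1r^2q_t(q_t'-q_t)$. It follows that $\frac{\mathrm d}{\mathrm dt}E_R+cD_R\leq\Phi(R)+CR^2$. At $r=R$,
\[
R^2|\Phi|\leq C(|m''|+m')(1+|\ln m'|)+C\big(|p'|+|z'|+|R^2q_t|\big).
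\]
Since $m'>0$ and $m'''$ is bounded, Taylor's formula gives $m''^2\leq Cm'$. Thus $m''\ln m'\preceq|m''|$. Interpolation and \eqref{eq:q} now give $R^2\Phi(R)\preceq A_R$, which proves \eqref{dE}.

Let $\lambda$ be given by Lemma~\ref{le:close}(a). Then $|L-L_\lambda|+z^2+z'^2\preceq N_Rr$, and the integral of this expression against $r^{-1}\dd r$ over $(0,\rho)$ is $\preceq N_R\rho$. As $r^2q_t$ is bounded, H\"older's inequality gives
\[
\int_0^\rho(r^2q_t)^2\frac{\dd r}r\leq C\int_0^\rho|rq_t|^{1-\eta}r^{1-\eta}\frac{\dd r}r\leq C_\eta(N_R\rho)^{1-\eta}.
\]
Finally,
\[
E_*-\int_0^\rho L_\lambda\frac{\dd r}r\preceq32-m_\lambda(\rho)\leq|m(\rho,t)-32|+CN_R\rho .
\]
Indeed, if $\rho\leq\lambda$, then $32-m_\lambda(\rho)\geq16$. For $r\geq\lambda$ we have $L_\lambda\preceq(\lambda/r)^4$ and $32-m_\lambda\geq c(\lambda/r)^4$. This proves \eqref{Ebound}.
\end{proof}

The two estimates combine into a Riccati inequality. For a finite $t_*\leq T$, put
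\[
I_R:=[t_*-3R^2,\,t_*-R^2/3]\subset\hat I_R:=[t_*-4R^2,\,t_*-R^2/4].
\]

\begin{lemma}\label{le:riccati}
Let $R\leq1/2$, $\hat I_R\subset[t_0,T)$ and $\zeta\in(0,1]$, and set
\[
\Sigma:=\zeta^2+\sup_{t\in\hat I_R}\Big(A_R+|m(\zeta R,t)-32|+|E_R-E_{\zeta R}|\Big).
\]
If $\zeta=1$ or $\Sigma\leq1$, then
\[
\int_{I_R}N_R^2\dd t+\sup_{(0,R]\times I_R}\Gamma^2\preceq\Sigma .
\]
In particular, we always have
\begin{equation}\label{universal}
\int_{I_R}N_R^2\dd t\leq C .
\end{equation}
\end{lemma}

\begin{proof}
In both cases $\Sigma\leq C$. Fix $\eta<1/2$ and put $B=\Sigma^{1-2\eta}$. We use \eqref{Ebound} with $\rho=\zeta R$, together with the elementary inequality $(\zeta RN_R)^{1-\eta}\leq\zeta^{2-2\eta}+\zeta^{1-2\eta}RN_R$. This and \eqref{dE} give, on $\hat I_R$,
\[
(E_R-E_*)^2\leq CB\,(B+R^2D_R),\qquad \frac{\mathrm d}{\mathrm dt}E_R+cD_R\leq\frac{CB}{R^2}.
\]
Thus $Y=(E_R-E_*)/B$ satisfies $R^2Y_t\leq C-cY^2$ on $\hat I_R$. Comparison with the corresponding ODE bounds $Y$ from above on $I_R$, whatever its initial value. It also bounds $Y$ from below on $I_R$, since otherwise $Y$ would reach $-\infty$ within $\hat I_R$. Integrating the energy inequality over $I_R$, we get $\int_{I_R}N_R^2\dd t\leq CB$.

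By Lemma~\ref{le:defect}, $r^{-2}\int_{I_R}\Gamma^2(r,t)\dd t\leq CB$ for each $r\leq R$. The pointwise bound follows by interpolation in the variable $t/r^2$, applied to $y,k,H,z,z'$ on subintervals of $I_R$ of length $r^2$.
\end{proof}

\section{Chemotactic collapse}\label{sec:collapse}

We now describe a blowup solution in terms of its concentration scale. In this section and the next, $T<\infty$, $t_0=T/2$ and $t_*=T$, and constants may depend on the solution. We write
\[
\sigma:=T-t .
\]

\subsection{Concentration of a single steady state}

\begin{lemma}\label{le:bubble}
We have $m(r,T)\to32$ as $r\to0$. For $t$ near $T$, the equation $p(\cdot,t)=4$ has a smallest root $\lambda(t)>0$. It is continuous in $t$, and
\[
b(t):=\frac{\lambda^2(t)}{\sigma}\to0\quad\text{as }t\uparrow T,\qquad
\Xi_{\lambda(t)}(r,t)\to0\quad\text{as }(r,t)\to(0,T).
\]
\end{lemma}

\begin{proof}
Let $m_*=\lim_{r\to0}m(r,T)$. If $m_*=0$, then Lemma~\ref{le:epsreg} applies with a fixed $\ell$ at all times near $T$. As $u\leq Cr^{-4}$, the function $u$ would be bounded. Hence $m_*>0$.

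Take $r_j\to0$ and $t_j=T$ in Lemma~\ref{le:liouville}. Since $m$ increases in $r$, the limit satisfies $\bar m\leq m(r_1,T)$ for every $r_1>0$. So $\bar m\leq m_*$, while $\bar m(\cdot,0)=m_*$. The strong maximum principle for \eqref{eq:m} gives $\bar m\equiv m_*$. Therefore, for every $\zeta>0$,
\begin{equation}\label{outerlimit}
(m,p,q)\to\big(m_*,\tfrac14m_*,\tfrac14m_*\big)\quad\text{as }r\to0\text{ with }r\geq\zeta\sqrt\sigma,
\end{equation}
and the scale-invariant derivatives tend to zero there.

By \eqref{universal}, each $I_R$ contains a time at which $RN_R\leq C$. Lemma~\ref{le:close}(a) gives $\lambda_R$ with $|m-m_{\lambda_R}|\leq Cr/R$ on $(0,R]$ at that time. Let $R\to0$ along a sequence for which $\lambda_R/R\to\bar\lambda\in[0,\infty]$. Then \eqref{outerlimit} yields $|m_*-m_{\bar\lambda}(\zeta)|\leq C\zeta$ for all $\zeta\in(0,1]$. As $m_*>0$, letting $\zeta\to0$ forces $\bar\lambda=0$ and $m_*=32$.

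Now fix $\zeta<1$ in Lemma~\ref{le:riccati}. By \eqref{outerlimit} and \eqref{L}, $\Sigma\to\zeta^2$ as $R\to0$. Since $\zeta$ is arbitrary, $\sup_{(0,R]\times I_R}\Gamma\to0$. Lemma~\ref{le:close}(b) provides $\lambda(t)$, its continuity, and the convergence $\Xi_{\lambda(t)}\to0$ for $r\leq\sqrt\sigma$. Finally, \eqref{outerlimit} gives $b\to0$ and the convergence for $r\geq\sqrt\sigma$.
\end{proof}

\subsection{Estimates outside the core}

Fix a smooth cutoff $0\leq\chi\leq1$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. We regard
\[
n(r,t):=\chi(4r)\,\big(m(r,t)-32\big)
\]
as a radial function on $\R^6$, and put $S:=n_t-\Delta_{\R^6}n$. By \eqref{eq:m},
\begin{equation}\label{S}
S=\frac{(p-8)m'}{r^2}\quad\text{for }r\leq\frac14 .
\end{equation}
For $r\geq1/4$ the function $S$ is bounded, and it vanishes for $r\geq1/2$. We define the excess mass as the Gaussian average
\[
\alpha(t):=\int_0^\infty n(r,t)\,G(r,\sigma)\,r^5\dd r,\qquad G(r,\sigma):=\frac{\e^{-r^2/(4\sigma)}}{64\sigma^3}.
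\]
Here $G$ is the heat kernel of $\R^6$ multiplied by $|\mathbb S^5|=\pi^3$, so that $Gr^5\dd r$ is a probability measure. We have $\alpha(t)\to0$ by Lemma~\ref{le:bubble}, and
\begin{equation}\label{alphat}
\alpha_t=\int_0^\infty S\,G\,r^5\dd r .
\end{equation}

At this point $b$ and $\alpha$ might still oscillate strongly, so we work with regular majorants. Fix $\sigma_0\leq\min\{1,T/2\}$ such that $\lambda$ is defined and continuous for $\sigma\leq\sigma_0$.

\begin{definition}
A \emph{gauge} is a positive nondecreasing function $\psi$ on $(0,1]$ such that $\psi(\sigma)/\sigma$ is nonincreasing. A gauge $\eps$ is \emph{admissible} if $\eps(0+)=0$, the function $\theta(\sigma):=\max\{\eps^2(\sigma),\sigma\}$ is a gauge, and
\[
b(t)+|\alpha(t)|\leq C\eps(\sigma)\quad\text{for }\sigma\leq\sigma_0 .
\]
\end{definition}

Gauges are continuous and change by a bounded factor when their argument does. Until the end of Section~\ref{sec:laws}, $\eps$ is an admissible gauge, on which constants may depend. We have $\sigma\leq\theta\leq C\eps$. Put
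\[
\omega:=\frac{\sigma\eps(\sigma)}{r^2},\qquad W_1:=\omega+\eps(r^2),\qquad W_2:=\omega^2+\theta(r^2),
\]
so that $\lambda^2/r^2\leq C\omega$. We shall use the operators
\[
\cL_1F:=r^2F_t-F''+4F,\qquad \cL_2F:=r^2F_t-F''-(p-6)F'+(2p-8-p')F .
\]

\begin{lemma}\label{le:barrier}
Let $j\in\{1,2\}$, and let $F$ be smooth and bounded for $0<r\leq1$, $0<\sigma\leq\sigma_0$. If $\cL_jF\preceq W_j$ there, then $F\preceq W_j$.
\end{lemma}

\begin{proof}
Let $\psi=\eps$ if $j=1$ and $\psi=\theta$ if $j=2$, so that $\eps^j\leq\psi$. Fix $\gamma\in(0,1)$. The function $\Lambda(\sigma)=\int_0^\sigma\eps$ lies between $\sigma\eps/2$ and $\sigma\eps$. When $(p,p')=(8,0)$, we have
\begin{equation}\label{powers}
\cL_jr^\nu=(2-\nu)(\nu+2j)\,r^\nu .
\end{equation}
By Lemma~\ref{le:bubble}, we can thus choose $C_0$ large, and then $r_1$ and $\sigma_1$ small, so that $\cL_jr^\nu\geq cr^\nu$ for $\nu\in\{-2j\gamma,0,2\gamma\}$ in
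\[
\mathcal O:=\{C_0\Lambda(\sigma)<r^2<r_1^2,\ 0<\sigma<\sigma_1\}.
\]
We also arrange that $C_0\Lambda(\sigma)\leq\sigma<r_1^2$ for $\sigma\leq\sigma_1$. The case $\nu=0$ shows that the maximum principle holds in $\mathcal O$. Outside $\mathcal O$ we have $W_j\geq c$, and there is nothing to prove.

For a parameter $\varsigma\in(0,1]$, put
\[
B_1:=\chi\Big(\frac{r^2}\sigma\Big)\Big(\frac{\Lambda(\sigma)}{r^2}\Big)^{j\gamma},\qquad
B_2:=\psi(\varsigma)^\gamma\Big(1+\Big(\frac{r^2}{\varsigma}\Big)^\gamma\Big)\geq\psi(r^2)^\gamma .
\]
For $r^2\leq\sigma$ we have $r^2\partial_tB_1\geq-4(r^2/\sigma)B_1$. Hence $\cL_jB_1\geq c\,\omega^{j\gamma}$ for $r^2\leq c_2\sigma$, with some small $c_2$. For $r^2\geq c_2\sigma$, both $|\cL_jB_1|$ and $\omega^{j\gamma}$ are at most $C\eps(\sigma)^{j\gamma}\leq C\psi(r^2)^\gamma$. Also $\cL_jB_2\geq cB_2$.

For large $C_1$, the function $B=B_1+C_1B_2$ therefore satisfies $\cL_jB\geq cW_j^\gamma$ in $\mathcal O$, and $B\geq c$ on the parabolic boundary of $\mathcal O$. These constants do not depend on $\varsigma$. By comparison, $|F|\leq CB$ in $\mathcal O$. At a given point we choose $\varsigma=r^2$, and obtain $|F|\leq CW_j^\gamma$.
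\end{proof}

We apply this to $m'$, $q$ and $z$ in turn.

\begin{lemma}\label{le:outer}
For $r\leq1$ and $\sigma\leq\sigma_0$,
\begin{gather}
m'\preceq W_2,\label{o1}\\
m-32-\alpha\preceq\omega^2+\theta(\sigma)\quad\text{if }r^2\leq4\sigma,\label{o2}\\
|m-32|+|p-8|+|q-8|+|p'|+|q'|+|r^2q_t|\preceq W_1.\label{o3}
\end{gather}
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:m} gives $\cL_2m'=0$, whence \eqref{o1}. Integration in $\xi$ then yields
\[
m(r,t)-m(\sqrt\sigma,t)\preceq\omega^2+\theta(\sigma)\Big(1+\frac{r^2}\sigma\Big).
\]
For $r<\sqrt\sigma$, note here that we may assume $\omega\leq1$, so that the $\xi$-interval has length at most $|\ln\eps(\sigma)|\leq C+|\ln\theta(\sigma)|$. We average against $Gr^5\dd r$. The cutoff contributes $O(\e^{-c/\sigma})$, and we get $\alpha-(m(\sqrt\sigma,t)-32)\preceq\theta(\sigma)$. This proves \eqref{o2}.

For $r^2\leq\sigma$ we have $|\alpha|+\theta(\sigma)\leq C\omega$, so \eqref{o2} gives $m-32\preceq W_1$. For $\sigma\leq r^2\leq\sigma_0$, we have $r^2m_t\preceq\theta(r^2)$ by \eqref{eq:m}, \eqref{o1} and interpolation. Integrating from the time $T-r^2$, we find $m-32\preceq W_1$ there as well. For $r^2\geq\sigma_0$ this bound is trivial.

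Consequently $\cL_1(q-8)=m-32-\delta r^2q\preceq W_1$, and so $q-8\preceq W_1$. By interpolation and \eqref{eq:q}, the same holds for $q'$ and $r^2q_t$. Then $z\preceq W_1$ by \eqref{eq:z}, where we use Lemma~\ref{le:barrier} once more if $\tau=1$. Interpolation gives the bound for $p'$.
\end{proof}

\subsection{Estimates in the core}

Inserted into Lemma~\ref{le:riccati}, these bounds make Lemma~\ref{le:bubble} quantitative.

\begin{lemma}\label{le:inner}
For small $R$, with $\eps=\eps(R^2)$,
\[
\int_{I_R}N_R^2\dd t\preceq\eps^{2/3}\qquad\text{and}\qquad \Xi_{\lambda(t)}\preceq\eps^{1/3}\quad\text{in }(0,R]\times I_R .
\]
\end{lemma}

\begin{proof}
Take $\zeta=\eps^{1/3}$. On $\hat I_R$ we have $A_R\preceq\eps$ by \eqref{o3}. For $\zeta R\leq r\leq R$ we have $\omega\leq C\eps^{1/3}$. There $m'+|m-32|\preceq\eps^{2/3}$ by \eqref{o1} and \eqref{o2}, and all terms in \eqref{o3} are $\preceq\eps^{1/3}$. By \eqref{L}, $\cE\preceq\eps^{2/3}$ on this $\xi$-interval, whose length is $\frac13|\ln\eps|$. Hence $\Sigma\preceq\eps^{2/3}$, and Lemmas~\ref{le:riccati} and~\ref{le:close}(b) apply.
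\end{proof}

\section{Blowup rate and profile}\label{sec:rate}

In this section we justify the two laws found in Section~\ref{sec:formal} and deduce Theorem~\ref{thm} from them.

\subsection{Evolution of the scale and of the excess mass}\label{sec:laws}

If $F\preceq W$ and $W$ is bounded below by a fixed power of $\eps$, then $|F|\leq C_\eta\eps^{-\eta}W$ for every $\eta>0$. We use this to integrate such bounds.

\begin{lemma}\label{le:law1}
For small $R$, let $\eps=\eps(R^2)$, $\rho=\eps^{2/9}R$, $t_1=T-R^2$ and $t_2=T-R^2/2$. Then
\begin{equation}\label{law1}
6\kappa\big(\lambda^2(t_1)-\lambda^2(t_2)\big)=\int_{t_1}^{t_2}\big(m(\rho,t)-32\big)\dd t+O\big(R^2\eps^{11/10}\big).
\end{equation}
\end{lemma}

\begin{proof}
For $t\in[t_1,t_2]$, consider the corrected second moment
\[
J(t):=\int_0^\rho\Big(32-m+\tfrac23(1+\tau)\big(32-M(p)\big)-g(p)z\Big)r\dd r .
\]
By \eqref{poly},
\[
J_t=-\int_0^\rho\big(m_t+g\,(q_t+\tau p_t)+azp_t\big)r\dd r .
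\]
We add the integral of \eqref{H}, and use \eqref{eq:R} and $p'=g+y$. This gives
\[
J_t+H(\rho,t)=\int_0^\rho\Big(y\,(q_t+\tau p_t)-azp_t+p'(\delta q+\tau p)\Big)r\dd r .
\]
By Lemma~\ref{le:defect}, the Cauchy--Schwarz inequality and $N_R\geq1$, the right-hand side is $O(\rho^2N_R^2)$. So Lemma~\ref{le:inner} yields
\begin{equation}\label{J1}
R^{-2}\int_{t_1}^{t_2}|J_t+H(\rho,t)|\dd t\preceq\eps^{4/9+2/3}=\eps^{10/9}.
\end{equation}
At $r=\rho$ we have $W_1\leq C\eps^{5/9}$ and $W_2\leq C\eps^{10/9}$, because $\theta(\rho^2)\leq\eps^2+\rho^2\leq C\eps^{13/9}$. By Lemma~\ref{le:outer}, at this radius
\begin{equation}\label{J2}
H-4(m-32)=m'+(p-8)(m-32)+\tfrac12p'^2-2(p-8)^2\preceq\eps^{10/9}.
\end{equation}

It remains to evaluate $J$. On a steady state its integrand equals $\frac13(5+2\tau)(32-m_\lambda)$. By \eqref{integrals} and \eqref{kappa}, the integral of this against $r\dd r$ over $(0,\infty)$ is $24\kappa\lambda^2$. Let $\rho_1=\eps^{4/9}R$. For $r\leq\rho_1$, the two integrands differ by $\preceq\eps^{1/3}$, by Lemma~\ref{le:inner}. For $r\geq\rho_1$, the stationary integrand is at most $C\omega^2$. For $\rho_1\leq r\leq\rho$, the integrand of $J$ is $\preceq\omega^2+\eps$, by Lemma~\ref{le:outer} and because $32-M(p)=O((p-8)^2)$ and $g(p)=O(|p-8|)$. Thus
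\begin{equation}\label{J3}
\frac{J-24\kappa\lambda^2}{R^2}\preceq\eps^{1/3}\frac{\rho_1^2}{R^2}+\eps^2\frac{R^2}{\rho_1^2}+\eps\frac{\rho^2}{R^2}\leq3\eps^{10/9}.
\end{equation}
Since $10/9>11/10$, \eqref{law1} follows from \eqref{J1}--\eqref{J3}.
\end{proof}

For the second law, write $S_\lambda:=(p_\lambda-8)m_\lambda'/r^2$.

\begin{lemma}\label{le:law2}
For small $\sigma$, with $\eps=\eps(\sigma)$, $\theta=\theta(\sigma)$ and $\lambda=\lambda(t)$,
\begin{gather}
\sigma^{-2}\int_0^{\sqrt\sigma}|S-S_\lambda|\,r^5\dd r\preceq\eps^{19/9}+\eps\theta,\label{source}\\
\sigma\alpha_t+6b^2\preceq\eps^{19/9}+\eps\theta.\label{law2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\rho_1^2=\eps^{8/9}\sigma$. For $r\leq\rho_1$, we have $r^2(S-S_\lambda)\preceq\eps^{1/3}$ by \eqref{S} and Lemma~\ref{le:inner}. For $\rho_1\leq r\leq\sqrt\sigma$, we have $r^2(|S|+|S_\lambda|)\preceq\omega^3+\omega\theta$ by Lemma~\ref{le:outer}. So the left-hand side of \eqref{source} is
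\[
\preceq\eps^{1/3}\frac{\rho_1^4}{\sigma^2}+\eps^3\frac{\sigma}{\rho_1^2}+\eps\theta=2\eps^{19/9}+\eps\theta .
\]
For $r^2\geq\sigma$, we have $r^2S\preceq\eps(r^2)\theta(r^2)\leq\eps\theta\,r^4/\sigma^2$. In \eqref{alphat}, this region contributes $\preceq\eps\theta$ to $\sigma\alpha_t$. Finally, \eqref{integrals} and the bound $\int_0^\infty|S_\lambda|r^6\dd r\leq C\lambda^5$ give
\[
\sigma\int_0^{\sqrt\sigma}S_\lambda\,G\,r^5\dd r=-\frac{384\lambda^4}{64\sigma^2}+O(b^{5/2})=-6b^2+O(\eps^{5/2}).
\]
Together with \eqref{source}, this proves \eqref{law2}.
\end{proof}

\subsection{Exclusion of fast collapse}

If the excess mass decayed quickly, the positivity of $u$ would make the core subcritical, and the core would expand. The next lemma makes this precise.

\begin{lemma}\label{le:nofast}
The function $(b+|\alpha|)/\sqrt\sigma$ is unbounded as $t\uparrow T$.
\end{lemma}

\begin{proof}
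Suppose not. Then $\eps=\sigma^{1/2}$ is admissible. Whenever $\eps=\sigma^\gamma$ is admissible with $\gamma\in[1/2,1)$, we have $\theta=\sigma$, and \eqref{law2} gives $\sigma\alpha_t=O(\sigma^{2\gamma})$. As $\alpha\to0$,
\begin{equation}\label{fastalpha}
\alpha=O(\sigma^{2\gamma}).
\end{equation}
By \eqref{o2}, the integrand in \eqref{law1} is then $\preceq\sigma^{10\gamma/9}+\sigma$. Summing \eqref{law1} over $R^2=2^{-i}\sigma$, $i\geq0$, gives $b\preceq\sigma^{11\gamma/10}+\sigma$. So $\gamma$ may be replaced by any exponent in $[1/2,\min\{1,11\gamma/10\})$. After finitely many steps we reach $\gamma=0.99$, which we now fix.

By \eqref{powers} and Lemma~\ref{le:bubble}, we have $\cL_2r^{2.1}\leq0<\cL_21$ in a region $\{C_0\lambda(t)<r<r_1,\ \sigma<\sigma_1\}$. If $\sigma_1$ is small, then $m'\geq c$ on its parabolic boundary. On $r=C_0\lambda(t)$ this follows from Lemma~\ref{le:bubble}. On $r=r_1$ it follows from $m'>0$, which persists at $t=T$ by the strong maximum principle. Since $\cL_2m'=0$, comparison gives
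\[
m'\geq c\,r^{2.1}\quad\text{in this region.}
\]

Let $R,\rho,t_1,t_2$ be as in Lemma~\ref{le:law1}, and let $t\in[t_1,t_2]$. The difference $n(r,t)-n(\rho,t)$ is bounded. It is nonnegative for $\rho\leq r\leq1/4$, and at least $cR^{2.1}$ for $R\leq r\leq2R$. Averaging against $Gr^5\dd r$, we find
\[
\alpha-\big(m(\rho,t)-32\big)\geq cR^{2.1}-C(\rho/R)^6-C\e^{-c/R^2}.
\]
Here $(\rho/R)^6=R^{2.64}$, and $\alpha=O(R^{3.96})$ by \eqref{fastalpha}. Hence $m(\rho,t)-32\leq-cR^{2.1}$. Since $\eps^{11/10}=R^{2.178}$, \eqref{law1} shows that $\lambda(T-R^2)<\lambda(T-R^2/2)$ for all small $R$. This is impossible, because $\lambda$ is positive and tends to zero.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm}(i)]
We regard all functions of time as functions of $s=-\ln\sigma$, and put $s_0=-\ln\sigma_0$. The function $F=b+|\alpha|$ is positive and continuous, and tends to zero. Define
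\begin{equation}\label{envelope}
\eps(s):=\max_{\bar s\geq s_0}F(\bar s)\,\e^{-(s-\bar s)_+/2}.
\end{equation}
Then $F\leq\eps$, the function $\eps$ is nonincreasing with limit zero, and $\e^{s/2}\eps$ is nondecreasing. As a function of $\sigma$, $\eps$ is therefore an admissible gauge, with $\theta\leq C\eps^2$. By \eqref{law2},
\[
\alpha_s=\sigma\alpha_t=-6b^2+O(\eps^{21/10}).
\]
By \eqref{o2}, the integrand in \eqref{law1} equals $\alpha+O(\eps^{11/10})$. We sum over $R^2=2^{-i}\sigma$ and integrate by parts, using $\sigma\alpha_t=O(\eps^2)$:
\[
6\kappa\lambda^2(t)=\int_t^T\alpha\dd\tilde t+O(\sigma\eps^{11/10})=\sigma\alpha(t)+O(\sigma\eps^{11/10}).
\]
Hence
\begin{equation}\label{ode}
\alpha=6\kappa b+O(\eps^{11/10}),\qquad \alpha_s=-\frac{\alpha^2}{6\kappa^2}+O(\eps^{21/10}).
\end{equation}

We claim that $\alpha(s)\geq\eps(s)/2$ for large $s$. Let the maximum in \eqref{envelope} be attained at $\bar s$. By Lemma~\ref{le:nofast}, $\e^{s/2}\eps(s)\to\infty$, and so $\bar s\to\infty$ as $s\to\infty$. The two monotonicity properties of $\eps$ imply $F(\bar s)=\eps(\bar s)$. Since $b>0$ and $6\kappa>2$, the first relation in \eqref{ode} gives $\alpha(\bar s)\geq\frac23\eps(\bar s)$. There are two cases.
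\begin{itemize}
\item If $\bar s\geq s$, then $\eps$ is constant on $[s,\bar s]$. By \eqref{ode}, $\alpha_s<0$ at each point of this interval where $\alpha\geq\eps/2$. Going backward from $\bar s$, we get $\alpha(s)\geq\alpha(\bar s)\geq\frac23\eps(s)$.
\item If $\bar s<s$, then $\eps(\tilde s)=\eps(\bar s)\e^{-(\tilde s-\bar s)/2}$ for $\tilde s\in[\bar s,s]$. Since $\alpha_s=O(\eps^2)$, we get $\alpha(s)\geq\frac23\eps(\bar s)-C\eps^2(\bar s)\geq\frac12\eps(s)$.
\end{itemize}
This proves the claim. Now \eqref{ode} becomes $(1/\alpha)_s=1/(6\kappa^2)+O(\alpha^{1/10})$. A first integration gives $\alpha\sim6\kappa^2/s$, and a second gives
\[
\alpha=\frac{6\kappa^2}s\big(1+O(s^{-1/10})\big),\qquad b=\frac\kappa s\big(1+O(s^{-1/10})\big).
\]
This is (i). We also record that $\eps$ is comparable to $1/|\ln\sigma|$ for small $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}(ii)]
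With $\lambda=\lambda(t)$, we have
\[
|\lambda^4u-X_0(x/\lambda)|\leq(\lambda/r)^4\,\Xi_\lambda,\qquad
|\lambda^2w-Y_0(x/\lambda)|\leq2(\lambda/r)^2\,\Xi_\lambda .
\]
As $\Xi_\lambda$ is bounded, Lemma~\ref{le:bubble} gives uniform convergence on $\{r\geq\zeta\lambda\}$ for every $\zeta>0$.

The right-hand side of \eqref{eq:m} vanishes on the steady states. So Lemma~\ref{le:bubble} and interpolation give $r^2m_t\to0$ as $(r,t)\to(0,T)$. Choose $\ell=c\lambda(t)$ with $c$ so small that $m_\lambda(\ell)\leq c_*/2$. For $t$ near $T$, it follows that $m(\ell,\cdot)\leq c_*$ on $[t-\ell^2,t]$. By Lemma~\ref{le:epsreg}, the functions $\lambda^4u(\lambda\,\cdot,t)$ and $\lambda^2w(\lambda\,\cdot,t)$ are equicontinuous near the origin. Hence the convergence is uniform in $\overline\Omega$. The formula for $\|u\|_{L^\infty}$ follows from (i), because $X_0(0)/\kappa^2=1944/(5+2\tau)^2$.
\end{proof}

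\begin{proof}[Proof of Theorem~\ref{thm}(iii)]
Let $f=r^{-4}m'(r,T)$. The distribution functions $2\pi^2m(\cdot,t)$ converge pointwise on $(0,1]$ to $2\pi^2m(\cdot,T)$, and $m(0+,T)=32$. This gives the convergence of measures and $f\in L^1(\Omega)$. It remains to show that $\ln^2r\cdot m'(r,T)\to3\kappa^2$.

Let $K=G/\pi^3$ be the heat kernel of $\R^6$, and fix a small $\sigma_1$. The source $S$ has compact support and satisfies $|S|\leq Cr^{-2}$. So Duhamel's formula may be differentiated away from the origin and evaluated at $t=T$. For $x\in\R^6$ with small $r=|x|$, it gives
\[
m'(r,T)=x\cdot\nabla n(x,T)=\int_0^{\sigma_1}\!\!\int_{\R^6}x\cdot\nabla K(x-\tilde x,\sigma)\,S(\tilde x,T-\sigma)\dd\tilde x\dd\sigma+O(r).
\]
We use the gauge \eqref{envelope}. Write $S=S_1+S_2$, where $S_1$ is the part of $S$ in $\{|\tilde x|^2\leq\sigma\eps(\sigma)^{1/6}\}$.

On the support of $S_2$ we have $\omega\leq\eps(\sigma)^{5/6}$. There also $\eps(\sigma)\leq C\eps(|\tilde x|^2)$, since $|\tilde x|^2\geq\sigma^2$. Lemma~\ref{le:outer} gives $|\tilde x|^2S_2\preceq|\ln|\tilde x||^{-5/2}$. As $\int_0^\infty|\nabla K(x,\sigma)|\dd\sigma\leq C|x|^{-5}$, the contribution of $S_2$ is at most
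\[
Cr\int_{|\tilde x|\leq1/2}|x-\tilde x|^{-5}|\tilde x|^{-2}\big|\ln|\tilde x|\big|^{-9/4}\dd\tilde x\leq C|\ln r|^{-9/4}+Cr^{1/2}.
\]
Here we have split the integral at $|\tilde x|=r^{1/2}$. This is $o(\ln^{-2}r)$.

The function $S_1$ is supported in $|\tilde x|=o(\sqrt\sigma)$. By \eqref{source}, \eqref{integrals} and (i),
\[
\int_0^\infty S_1\rho^5\dd\rho=-(384+o(1))\lambda^4,\qquad\int_0^\infty|S_1|\rho^5\dd\rho\leq C\lambda^4\qquad\text{as }\sigma\to0 .
\]
In the contribution of $S_1$, substitute $\sigma=r^2\varsigma$ and multiply by $\ln^2r$. For fixed $\varsigma$ we have $b^2\ln^2r\to\kappa^2/4$, and $r\partial_rG=-G/(2\varsigma)$. So the integrand with respect to $\varsigma$ converges to $\frac34\kappa^2\varsigma^{-2}\e^{-1/(4\varsigma)}$.

For $|\tilde x|^2\leq\sigma$ we have $|\nabla K(x-\tilde x,\sigma)|\leq C\sigma^{-7/2}\e^{-r^2/(16\sigma)}$. Hence the integrand is dominated by $C\varsigma^{-3/2}\e^{-1/(16\varsigma)}(1+|\ln\varsigma|)^2$. By dominated convergence,
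\[
\lim_{r\to0}\ln^2r\cdot m'(r,T)=\frac34\kappa^2\int_0^\infty\varsigma^{-2}\e^{-1/(4\varsigma)}\dd\varsigma=3\kappa^2 .\qedhere
\]
\end{proof}

\section{Global boundedness and stability of the collapse}\label{sec:complements}

Both propositions rest on \eqref{universal}, whose constant is uniform in time and on bounded sets of data.

\begin{proof}[Proof of Proposition~\ref{prop:global}]
We use the Lyapunov functional of \cite{FS17,MLL25},
\[
\mathcal F:=\int_\Omega\Big(u\ln u-uv+\frac12|\Delta v|^2+\frac{\delta+\tau}2|\nabla v|^2+\frac\tau2\big(\delta v^2+v_t^2\big)\Big)\dd x .
\]
Test the first equation of \eqref{sys} with $\ln u-v$ and the third with $v_t$, and eliminate $w$ by means of the second. This gives
\[
\frac{\mathrm d}{\mathrm dt}\mathcal F\leq-\int_\Omega u|\nabla(\ln u-v)|^2\dd x=-2\pi^2\int_0^1\frac{m_t^2}{m'}\,r\dd r .
\]
The value $v(1,t)$ is bounded, since $p$ and $\int_\Omega v$ are. Integrating by parts, we get
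\[
\frac{\mathcal F}{2\pi^2}\geq\int_0^1L\frac{\dd r}r-m(1,t)v(1,t)\geq\int_0^{1/2}L\frac{\dd r}r-C .
\]
By \eqref{universal}, every late time interval of length one contains a time at which $N_{1/2}\leq C$. At such times $\mathcal F\geq-C$, by Lemma~\ref{le:energy}. Hence $\int_1^\infty\int_0^1m_t^2\,r\dd r\dd t<\infty$.

Suppose that $\|u(\cdot,t_j)\|_{L^\infty}\to\infty$ for some $t_j\to\infty$. Along a subsequence, $m(\cdot,t_j+\cdot)$ converges in $C^\infty_{\mathrm{loc}}((0,1]\times\R)$ to a function $\bar m$ that does not depend on time. Apply Lemma~\ref{le:close}(a) at times in $[t_j,t_j+1]$ with $N_{1/2}\leq C$, and pass to a further subsequence. We obtain a function $\bar p$ and some $\bar\lambda\in[0,\infty]$ with
\[
\bar m''=(4-\bar p)\bar m'\quad\text{on }(0,1],\qquad|\bar m-m_{\bar\lambda}|+|\bar p-p_{\bar\lambda}|\leq Cr\quad\text{on }(0,1/2].
\]
If $\bar\lambda=0$, then $\bar p\to8$ as $r\to0$, and the boundedness of $\bar m'$ forces $\bar m'\equiv0$. Then $\bar m\equiv32$ and $\int_\Omega u_0=64\pi^2$, which was excluded.

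So $\bar\lambda>0$, and $\bar m(\ell)<c_*$ for some $\ell>0$. Lemma~\ref{le:epsreg} and the bound $u\leq Cr^{-4}$ show that $u(\cdot,t_j)$ is uniformly bounded, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Consider a solution with $T<\infty$, and fix a small $R>0$. Let $t_1=T-\sigma$ and $t_2=T-\sigma/2$ with $\sigma$ small. By Theorem~\ref{thm}(i), $\lambda^2(t_2)/\lambda^2(t_1)\to1/2$. Lemma~\ref{le:bubble} then gives $|p(r,t_2)-p(r,t_1)|\geq c$ for $\lambda(t_1)\leq r\leq2\lambda(t_1)$. By the Cauchy--Schwarz inequality,
\[
\int_{t_1}^{t_2}\!\!\int_0^Rp_t^2\,r\dd r\dd t\geq\frac{c\lambda^2(t_1)}\sigma\geq\frac c{|\ln\sigma|}.
\]
Summing over dyadic values of $\sigma$, we obtain
\begin{equation}\label{diverge}
\int_{T-2R^2}^T\int_0^Rp_t^2\,r\dd r\dd t=\infty .
\end{equation}

Take a sequence of data converging to those of this solution, and let $T_j$ be the maximal existence times. Continuous dependence gives $\liminf T_j\geq T$. By Lemma~\ref{le:bounds}, the corresponding functions $p^{(j)}$ converge to $p$ in $C^\infty_{\mathrm{loc}}((0,1]\times[T/2,T))$.

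Suppose that $T_j\geq T+R^2$ along a subsequence. Then \eqref{universal}, with $t_*=T+R^2$, bounds the integral in \eqref{diverge} for $p^{(j)}$ uniformly in $j$. By Fatou's lemma this contradicts \eqref{diverge}. Since $R$ is arbitrarily small, $T_j\to T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} F. Buseghin and C. Collot, \emph{Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller--Segel system}, arXiv:2606.20870.

\bibitem{CGMN} C. Collot, T.-E. Ghoul, N. Masmoudi and V. T. Nguyen, \emph{Refined description and stability for singular solutions of the 2D Keller--Segel system}, Comm. Pure Appl. Math. \textbf{75} (2022).

\bibitem{FK} S. Filippas and R. V. Kohn, \emph{Refined asymptotics for the blowup of $u_t-\Delta u=u^p$}, Comm. Pure Appl. Math. \textbf{45} (1992).

\bibitem{FS17} K. Fujie and T. Senba, \emph{Application of an Adams type inequality to a two-chemical substances chemotaxis system}, J. Differential Equations \textbf{263} (2017), 88--148.

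\bibitem{FS19} K. Fujie and T. Senba, \emph{Blowup of solutions to a two-chemical substances chemotaxis system in the critical dimension}, J. Differential Equations \textbf{266} (2019), 942--976.

\bibitem{HV96} M. A. Herrero and J. J. L. Vel\'azquez, \emph{Singularity patterns in a chemotaxis model}, Math. Ann. \textbf{306} (1996).

\bibitem{HV97} M. A. Herrero and J. J. L. Vel\'azquez, \emph{A blow-up mechanism for a chemotaxis model}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{24} (1997).

\bibitem{HL} T. Hosono and Ph. Lauren\c{c}ot, \emph{Global existence and boundedness of solutions to a fully parabolic chemotaxis system with indirect signal production in $\R^4$}, arXiv:2404.01724.

\bibitem{JL} W. J\"ager and S. Luckhaus, \emph{On explosions of solutions to a system of partial differential equations modelling chemotaxis}, Trans. Amer. Math. Soc. \textbf{329} (1992).

\bibitem{LSU} O. A. Lady\v{z}enskaja, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

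\bibitem{MLL25} X. Mao, M. Liu and Y. Li, \emph{Critical mass for finite-time chemotactic collapse in the critical dimension via comparison}, arXiv:2505.14278.

\bibitem{MLL26} X. Mao, M. Liu and Y. Li, \emph{Logarithmic energy--dissipation estimates for radial chemotaxis systems in critical dimensions}, arXiv:2611.37285.

\bibitem{Miz} N. Mizoguchi, \emph{Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system}, Comm. Pure Appl. Math. \textbf{75} (2022).

\bibitem{MW} N. Mizoguchi and M. Winkler, \emph{Blow-up in the two-dimensional parabolic Keller--Segel system}, preprint.

\bibitem{Nagai} T. Nagai, \emph{Blow-up of radially symmetric solutions to a chemotaxis system}, Adv. Math. Sci. Appl. \textbf{5} (1995).

\bibitem{RS} P. Rapha\"el and R. Schweyer, \emph{On the stability of critical chemotactic aggregation}, Math. Ann. \textbf{359} (2014).

\bibitem{SS} T. Senba and T. Suzuki, \emph{Chemotactic collapse in a parabolic-elliptic system of mathematical biology}, Adv. Differential Equations \textbf{6} (2001).

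\bibitem{Suz} T. Suzuki, \emph{Free energy and self-interacting particles}, Birkh\"auser, 2005.

\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps. I. Small critical Sobolev norm in high dimension}, Internat. Math. Res. Notices (2001).

\bibitem{TW} Y. Tao and M. Winkler, \emph{A switch in dimension dependence of critical blow-up exponents in a Keller--Segel system involving indirect signal production}, arXiv:2411.06475.

\bibitem{Win} M. Winkler, \emph{Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller--Segel system}, J. Math. Pures Appl. \textbf{100} (2013).

\end{thebibliography}

\end{document}
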